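\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Zero-surgery characterizes a knot in every concordance class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\spc}{\operatorname{Spin}^c}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\hfp}{\mathit{HF}^+}
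\newcommand{\hfkhat}{\widehat{\mathit{HFK}}}
\newcommand{\cut}{\mathbin{\backslash\!\backslash}}
\newcommand{\ta}{\mathbf{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\hS}{\hat\Sigma}

\begin{document}

\begin{abstract}
We prove that every knot in $S^3$ is smoothly concordant to a knot for which $0$ is a characterizing slope, and that each concordance class contains such knots of every sufficiently large genus. They are obtained by tying the bands of a flat plumbing basket into hyperbolic fibered knots. The examples found by Gabai, by Baldwin and Sivek, and by Merz and Santoro all have genus at most one.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

We call $r\in\Q$ a \emph{characterizing slope} for a knot $K\subset S^3$ when no other knot has the same $r$-surgery, so that
\[ S^3_r(J)\cong S^3_r(K) \quad\Longrightarrow\quad J=K, \]
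where $\cong$ denotes orientation-preserving homeomorphism. Positive results for the slope $0$ have been hard to come by. Gabai \cite{gabai3} showed that the genus and fiberedness of $K$ can be read off from $S^3_0(K)$, which settles the unknot, the trefoils, and the figure eight. Baldwin and Sivek added $5_2$ \cite{bs-52} and then an infinite family \cite{bs-zero}, the genus one knots whose top knot Floer homology has dimension two. Recently Merz and Santoro \cite{merz-santoro} treated all untwisted Whitehead doubles and most twisted ones. Each of these knots has genus at most one, so they can only represent concordance classes of slice genus at most one. Our main result is that every class is represented:

\begin{theorem} \label{thm:main}
Every knot in $S^3$ is smoothly concordant to a knot for which $0$ is a characterizing slope. Moreover, each concordance class contains such knots of every sufficiently large genus.
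\end{theorem}

The knots in question are explicit. A \emph{flat basket} is a surface made of one page of the trivial open book on $S^3$ together with untwisted bands lying in distinct other pages. Every knot bounds one \cite{fhk}. The feet of the bands determine a chord diagram, and we say that the basket is \emph{connected} if the graph recording which chords cross is connected.

\begin{theorem} \label{thm:basket}
Let $B$ be a connected flat basket with $2g$ bands, whose boundary is a knot with Alexander polynomial different from $1$. Tie the bands of $B$, with zero framing, into hyperbolic fibered knots $C_1,\dots,C_{2g}$, and let $K$ be the boundary of the resulting surface. Then $K$ has genus $g$, and $0$ is a characterizing slope for $K$.
\end{theorem}

Theorem~\ref{thm:main} follows by taking the $C_j$ to be slice. We also obtain the following.

\begin{corollary} \label{cor:genus}
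For each $g\geq2$, the slope $0$ characterizes infinitely many non-fibered knots of genus $g$. Every knot is S-equivalent to a knot characterized by its $0$-surgery; in particular, such knots realize every Alexander polynomial.
\end{corollary}

In the other direction, pairs of knots with a common $0$-surgery go back to Brakes \cite{brakes}, and infinite families to Osoinach \cite{osoinach}. Such knots need not be concordant \cite{yasui}. Replacing a knot by a partner of this kind has become a way to study sliceness, as in Piccirillo's work on the Conway knot \cite{piccirillo} and the program of Manolescu and Piccirillo \cite{manolescu-piccirillo}. Theorem~\ref{thm:main} shows that the existence of a partner can never be deduced from the concordance class alone.

The proof in \cite{bs-zero} rests on a list of all knots with a given top knot Floer homology, and no such list is available for our knots. There is also a difficulty that first appears in genus two. If $S^3_0(J)\cong S^3_0(K)$, then the dual knot $J^*$ meets a capped-off Seifert surface $R$ once. Even if we know the arc in which $J^*$ meets the complement of $R$, we must still find the path in $R$ that joins its endpoints. This path does not affect $J$ when $R$ is a torus, but in higher genus it can be any element of a surface group. We proceed in two steps. First we use sutured Floer homology to show that $J^*$ misses the exteriors of the $C_j$. These exteriors then lie in the 3-sphere containing $J$, and their complement there must be the exterior of an unlink. Then we show that this last condition determines both the arc and the path.

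Several ingredients come from earlier work. The fact that sutured decompositions of a Seifert surface complement stay taut after $0$-surgery is central to \cite{gabai3}, and we use a Floer-theoretic form of it. Lemma~\ref{lem:inequality} is a Heegaard Floer relative of an inequality of Li and Ye \cite{li-ye-heegaard}. Our use of Juh\'asz's polytope \cite{juhasz-polytope} to find product annuli follows their study of nearly fibered knots \cite{li-ye-guts}, where the three parallel sutures of Lemma~\ref{lem:empty} also appear. Lemma~\ref{lem:dual-curves} applies Gabai's Dehn filling theorem to an unknot, as is done in \cite{gabai-band} and \cite{merz-santoro}.

\subsection*{Organization}
In Section~\ref{sec:baskets} we describe the $0$-surgeries on our knots, and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:genus} from Theorem~\ref{thm:basket}. Section~\ref{sec:simple} contains general results about dual knots and sutured Floer homology. We apply them in Section~\ref{sec:tori} to move $J^*$ off the companion exteriors. In Section~\ref{sec:part1} we show that the exterior of $J$ has the same form as that of $K$, and in Section~\ref{sec:part2} we match up the two descriptions.

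\section{Baskets with knotted bands} \label{sec:baskets}

We first give a description of $K$ that is adapted to $0$-surgery. Let $B$ be a flat basket with $n=2g$ bands and connected boundary. As an abstract surface it is built from a polygon with $2n$ sides. The sides are paired so that the quotient is a closed oriented surface $\hS$ of genus $g$, in which all of the corners become a single point $v$, and then $B$ is identified with $\Sigma=\hS\setminus N(v)$. The sides become loops $\beta_1,\dots,\beta_n$ based at $v$. The core of the $j$th band closes up to a curve $x_j$, namely the chord joining the midpoints of the two sides that form $\beta_j$. We call $(\hS,v,x_1,\dots,x_n)$ a \emph{polygon model}. The $x_j$ are a basis of $H_1(\Sigma)$. If two of the chords cross then $x_i\cdot x_j=\pm1$, and otherwise $x_i$ and $x_j$ are disjoint.

Let $t_j\in S^1$ label the page containing the $j$th band, and set
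\[ \ell_j=x_j\times\{t_j\}\subset\Sigma\times S^1. \]
Let $\mu_j$ be the meridian of $\ell_j$, and let $\lambda_j$ be the longitude given by the level surface. We view $\Sigma\times S^1$ as the exterior of the binding of the open book $(\Sigma,\mathrm{id})$ on $\#^n(S^1\times S^2)$. The arcs $\beta_j\cap\Sigma$ sweep out spheres dual to the $\ell_j$, so the exterior of $\bigcup\ell_j$ in this manifold is the exterior of an unlink $\eta$ with longitudes $\mu_j$. Filling along the $\lambda_j$ cancels the $1$-handles and slides the $j$th band into the page $t_j$. This yields $S^3$, in which a page of the open book has become $B$ and $\eta_j$ is a small circle around the $j$th band. (Filling along $\lambda_j\pm\mu_j$ would give the usual description of a Hopf plumbing.)

Tying the $j$th band into $C_j$ replaces $N(\eta_j)$ with the exterior $E_j$ of $C_j$. We therefore have
\begin{equation} \label{eq:model}
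\begin{aligned}
S^3\setminus N(K)&=\Big((\Sigma\times S^1)\setminus\bigcup N(\ell_j)\Big)\cup E_1\cup\dots\cup E_n,\\
S^3_0(K)&=Q\cup E_1\cup\dots\cup E_n,\qquad Q=(\hS\times S^1)\setminus\bigcup N(\ell_j).
\end{aligned}
\end{equation}
The meridian and Seifert longitude of $C_j$ are glued to $\mu_j$ and $\lambda_j$, and the meridian of $K$ is the $S^1$ factor. The manifold $Q$ is irreducible with incompressible boundary, so each $E_j$ is a JSJ piece of $S^3_0(K)$.

Tying up the bands does not change the Seifert matrix $V$. If we list the bands in the order of their pages, then up to sign conventions $V_{ij}=x_i\cdot x_j$ for $i<j$ and $V_{ij}=0$ otherwise. Hence $\Delta_K$ has degree less than $g$, and the hypothesis $\Delta_K\neq1$ forces $g\geq2$.

\begin{lemma} \label{lem:genus}
The knot $K$ has genus $g$, and it is not fibered.
\end{lemma}

\begin{proof}
Cut $S^3_0(K)$ along $n$ copies of $\hS$, one between each pair of consecutive $\ell_j$. Two product annuli decompose the $j$th layer into a product and a copy of $E_j$ with two sutures of slope $\lambda_j$. These are taut because $C_j$ is nontrivial. So $\hS$ is norm-minimizing and $g(K)=g$. Since $\deg\Delta_K<g$, the knot is not fibered.
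\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:genus}, assuming Theorem~\ref{thm:basket}]
Let $K_0$ be a knot with $\Delta_{K_0}\neq1$. By \cite{fhk} it bounds a flat basket. Choose two adjacent feet, and add a band $y$ whose chord encloses just those two feet. Then add a band $z$ whose chord encloses just one foot of $y$. The curve $x_z$ bounds a compressing disk. Compressing along it and retracting the band $y$ recovers the original surface, so the boundary is still $K_0$. This move raises the genus by one, and it joins two components of the crossing graph if the chosen feet belong to different components. Hence $K_0$ bounds connected flat baskets of every sufficiently large genus.

Apply Theorem~\ref{thm:basket} to these baskets, with every $C_j$ equal to $8_{20}$, which is hyperbolic, fibered, and slice. Tying a band into a slice knot with zero framing changes neither the concordance class of the boundary nor the Seifert matrix. Every concordance class contains a knot $K_0$ with $\Delta_{K_0}\neq1$, since we can add a copy of $8_{20}$. This proves Theorem~\ref{thm:main}. It also proves the claim about S-equivalence, because knots with $\Delta=1$ are S-equivalent to the unknot.

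Finally, take the $4g$-gon with opposite sides paired, and put the bands in rotational order. All of the chords cross, and $V_{ij}=1$ for all $i<j$, so $\det(V-tV^T)=(t^{2g}+t)/(t+1)$. Theorem~\ref{thm:basket} thus applies for all $g\geq2$. Varying the $C_j$ gives infinitely many knots, which are distinguished by their JSJ decompositions.
\end{proof}

\section{Simple tangles} \label{sec:simple}

In this section we show that a dual knot is as simple as possible from the point of view of sutured Floer homology, and that it remains so under sutured decompositions.

We work over $\F=\Z/2\Z$. We omit the sutures from the notation, and write $N\cut S$ for the decomposition of $N$ along $S$. For a balanced sutured manifold $N$, let $\supp(N)$ be the set of $\spc$ structures in which $\SFH(N)$ is nonzero; differences of $\spc$ structures lie in $H_1(N)$. A decomposing surface is \emph{open} if it has no closed components. It is \emph{nice} if it is open and its closed boundary curves in each component of $R(N)$ are parallel, coherently oriented, and boundary-coherent, the last condition being automatic for curves that are nonzero in $H_1(R(N))$. It is \emph{groomed} if it meets each component of $R(N)$ either in parallel, coherently oriented, nonseparating closed curves, or in arcs which meet each boundary circle of that component with a single sign. Finally, $N$ is \emph{reduced} if every incompressible product annulus is parallel to a suture, and \emph{horizontally prime} if every horizontal surface is parallel to $R_\pm(N)$; see \cite[\S2]{juhasz-polytope}.

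We will use the following facts about a balanced sutured manifold $N$. Juh\'asz works over $\Z$, but his nonvanishing results produce $\Z$ summands and so they hold over $\F$.

\begin{enumerate}[(S1),leftmargin=3em]
\item If $N$ is irreducible, then it is taut if and only if $\SFH(N)\neq0$, and it is a product if and only if $N$ is taut and $\dim\SFH(N)=1$ \cite{juhasz-sutured,juhasz-decomp,juhasz-polytope}. (We only detect products when $H_2(N)=0$.)

\item If $S$ is nice, then $\SFH(N\cut S)$ is the summand of $\SFH(N)$ in the \emph{outer} $\spc$ structures, those represented by a vector field which is nowhere opposite to the normal of $S$ \cite[Theorem~1.3]{juhasz-decomp}. The difference of two outer structures has intersection number zero with $S$. The isomorphism comes from a bijection of generators which respects differences, so if two elements of $\supp(N\cut S)$ differ by $h$, then two elements of $\supp(N)$ differ by the image of $h$. If $\partial N$ is connected, $[S]=0$ in $H_2(N,\partial N)$, and the summand is nonzero, then it is all of $\SFH(N)$ \cite[\S\S4--5]{juhasz-polytope}.

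\item If $A$ is a product annulus whose boundary circles are both nonzero in $H_1(R(N))$, then $\dim\SFH(N\cut A)=\dim\SFH(N)$ \cite[Proposition~6.7]{km-excision}. If $N$ is taut and $H_2(N)=0$, then this holds for any incompressible product annulus, and up to product components $N\cut A$ is obtained by nice decompositions supported near $A\cup\partial N$.

\item A solid torus with $2r$ longitudinal sutures has $\dim\SFH=2^{r-1}$. Its support consists of $r$ structures, with consecutive ones differing by the core \cite[Proposition~9.1]{juhasz-polytope}.

\item If $N$ is taut, then some finite family of disjoint incompressible product annuli, none parallel to another or to a suture, cuts it into reduced pieces. If $N$ is connected, taut, reduced, horizontally prime, and not a product, and $H_2(N)=0$, then the differences of elements of $\supp(N)$ span $H_1(N;\Q)$ \cite[Proposition~2.15 and Theorem~3]{juhasz-polytope}.

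\item If $N$ is taut, then every nonzero class in $H_2(N,\partial N)$ is represented by a groomed surface $S$ with $N\cut S$ taut \cite[Lemma~0.7]{gabai2}. The decomposition stays taut if we discard some components of $S$ \cite[Lemma~3.5]{gabai1}.
\end{enumerate}

The second part of (S3) is \cite[Lemma~8.9]{juhasz-decomp} unless both circles of $\partial A$ are nullhomologous in $R(N)$. In that case, let $F\subset R_+(N)$ be the subsurface bounded by one of them, and decompose along a pushoff of $A\cup F$ instead. This surface is nice and separating, and the result is $N\cut A$ with a copy of $F\times I$ attached. We remove that copy by decomposing along a nonseparating product annulus inside it and then along $A$.

A \emph{tangle} in $N$ is a disjoint union $\ta$ of properly embedded arcs, each running from $R_-(N)$ to $R_+(N)$. Its exterior $X$ is balanced, with one extra meridional suture for each arc. Extending vector fields along the arcs gives a map $\spc(X)\to\spc(N)$.

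\begin{lemma} \label{lem:inequality}
Suppose that $H_2(N)=0$, or that $H_2(N)\cong\Z$ and $c_1(\ft)$ is nonzero on $H_2(N)$ for all $\ft\in\spc(N)$. Then for each $\ft$ we have
\[ \dim\SFH(N,\ft)\leq\sum_{\fs\mapsto\ft}\dim\SFH(X,\fs). \]
\end{lemma}

\begin{proof}
Take a Heegaard diagram for $X$, and cap off the boundary circles coming from $\ta$ to get a diagram for $N$, which we may assume is admissible. Let $n(\phi)$ be the total multiplicity of a domain $\phi$ in the caps. Weighting each holomorphic disk by $\tau^{n(\phi)}$ gives a finitely generated free complex over $\F[\tau]$ for each $\ft$. Setting $\tau=0$ computes the right side, and setting $\tau=1$ computes the left side. The homology over $\F(\tau)$ has dimension at most that at $\tau=0$.

By hypothesis there is a constant $b\in\Q$ such that $n=b\cdot\operatorname{ind}$ on periodic domains, where $\operatorname{ind}$ is the Maslov index. Hence there is a function $f$ on generators with $n(\phi)=b\operatorname{ind}(\phi)+f(\mathbf{x})-f(\mathbf{y})$ for all $\phi\in\pi_2(\mathbf{x},\mathbf{y})$. After adjoining a root of $\tau$ and rescaling the generators, the weighted differential becomes $\tau^b$ times the unweighted one. So the homology over $\F(\tau)$ has the same dimension as that at $\tau=1$.
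\end{proof}

\begin{definition}
For $N$ as in Lemma~\ref{lem:inequality}, a tangle $\ta$ is \emph{simple} if $\dim\SFH(X)=\dim\SFH(N)$. A \emph{cutting surface} for $(N,\ta)$ is an open decomposing surface $S\subset N$ which meets $\ta$ transversely and positively, such that $S^\circ=S\cap X$ is groomed and $X\cut S^\circ$ is taut.
\end{definition}

For a simple tangle, the inequality of Lemma~\ref{lem:inequality} is an equality for every $\ft$. In particular $\supp(N)$ is the image of $\supp(X)$. Note also that if $H_2(N)=0$ then $H_2(X)=0$, and $H_2(N\cut S)=0$ for every open $S$: a region bounded by a closed surface cannot contain anything that is attached to $\partial N$.

\begin{lemma} \label{lem:inherit}
Let $\ta$ be a simple tangle in a taut sutured manifold $N$.
\begin{enumerate}[(1)]
\item Modulo classes of closed surfaces, every class in $H_2(N,\partial N)$ is represented by a cutting surface.
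\item If $S$ is a cutting surface with $H_2(N\cut S)=0$, then $S$ is incompressible, each component of $N\cut S$ is taut, and the part of $\ta$ in each component is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
The exterior $X$ is taut by (S1). Pull the given class back along $H^1(N)\to H^1(X)$ and apply (S6). The class vanishes on the meridians of $\ta$, so the groomed surface meets the meridional sutures only in circles, which are oriented like the sutures. Cap these off with disks and discard any closed components. This proves (1).

For (2), both $S^\circ$ and $S$ are nice. If $\fs\in\spc(X)$ is outer for $S^\circ$, then its extension to $N$ is outer for $S$, because the intersections with $\ta$ are positive. So (S2) and simplicity give
\[ 0<\dim\SFH(X\cut S^\circ)\leq\sum_{\ft\text{ outer}}\ \sum_{\fs\mapsto\ft}\dim\SFH(X,\fs)=\dim\SFH(N\cut S). \]
Lemma~\ref{lem:inequality} gives the opposite inequality in each component of $N\cut S$, so equality holds in each. The components are irreducible because $S$ is open, and hence they are taut.

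Finally, the boundary of a compressing disk for $S$ would bound a disk $D$ in $R(N\cut S)$ that is not contained in $S$. An innermost curve of $\partial S$ in $D$ is then a closed curve in $R(N)$ which bounds a disk in $N$. This is impossible, since such curves are nonseparating in the incompressible surface $R(N)$.
\end{proof}

We want to apply this to the arc in which a dual knot meets the complement of a capped-off Seifert surface. That complement has no sutures, so we add some. Let $Y$ be a closed oriented 3-manifold, let $R\subset Y$ be a connected nonseparating surface of genus $g\geq2$, and let $c\subset R$ be a nonseparating curve. Write $M=Y\cut R$ and $\partial M=R_-\sqcup R_+$, and let $A_\pm\subset R_\pm$ be annular neighborhoods of the two copies of $c$. We define a balanced sutured manifold $M_c$ by
\[ R_+(M_c)=(R_+\setminus A_+)\cup A_-,\qquad R_-(M_c)=(R_-\setminus A_-)\cup A_+. \]
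Let $\hfp(Y|R)$ be the sum of the groups $\hfp(Y,\fs)$ with $\langle c_1(\fs),R\rangle=2g-2$.

\begin{lemma} \label{lem:closed}
We have $\dim\SFH(M_c)=4\dim\hfp(Y|R)$.
\end{lemma}

\begin{proof}
We use monopole Floer homology. The group $\HM(Y|R)$ of \cite{km-excision} is isomorphic to $\hfp(Y|R)$ \cite{klt}, and sutured monopole homology is isomorphic to $\SFH$ \cite{lekili,klt,bs-equivalence}. Form a closure $(\bar Y,\bar R)$ of $M_c$ by attaching $T\times[-1,1]$ along the sutures, with $T$ connected, and then gluing together the two boundary components. Thus $\SFH(M_c)\cong\HM(\bar Y|\bar R)$.

The union of $T\times\{0\}$ and pushoffs of $A_\pm$ is a closed connected oriented surface $G$. It is disjoint from a copy of $R$ pushed further into $M$, and
\[ [\bar R]=[R]+[G],\qquad \chi(\bar R)=\chi(R)+\chi(G). \]
By the adjunction inequality, $\HM(\bar Y|\bar R)$ is the summand in which $c_1$ takes the values $-\chi(R)$ on $R$ and $-\chi(G)$ on $G$. The same applies to the corresponding closure $\bar Y_0$ of $(R\times I)_c$.

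Now $\bar Y$ is obtained by cutting each of $Y$ and $\bar Y_0$ along $R$ and regluing. The excision isomorphism \cite[Theorem~3.1]{km-excision} is induced by a cobordism containing $G\times I$, so it restricts to an isomorphism
\[ \HM(Y|R)\otimes\HM(\bar Y_0|\bar R)\cong\HM(\bar Y|\bar R). \]
Two product annuli parallel to $c\times I$ cut $(R\times I)_c$ into a product and a solid torus with six longitudinal sutures. So the second factor has dimension $4$, by (S3) and (S4).
\end{proof}

\begin{proposition} \label{prop:simple}
Let $J\subset S^3$ have genus $g\geq2$, and let $R\subset Y=S^3_0(J)$ be a capped-off minimal genus Seifert surface. For any nonseparating curve $c\subset R\setminus J^*$, the manifold $M_c$ is taut and the arc $a=J^*\cap M$ is a simple tangle in it.
\end{proposition}

\begin{proof}
The group $H_2(M)$ is generated by $R$, on which the first Chern class of every $\spc$ structure on $M_c$ takes the value $\pm(2g-2)$. So Lemma~\ref{lem:inequality} applies.

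Let $X_J=M\setminus N(a)$ be the usual sutured complement of the Seifert surface. The exterior of $a$ in $M_c$ decomposes along parallel copies of $R_\pm(X_J)$ into $X_J$ and two collars. Product annuli cut each collar into a product and a solid torus with four longitudinal sutures. By (S2)--(S4), the exterior has $\dim\SFH=4\dim\SFH(X_J)$. On the other hand,
\[ 0\neq\SFH(X_J)\cong\hfkhat(J,g)\cong\hfp(Y|R) \]
by \cite[Theorem~1.5]{juhasz-decomp} and \cite[Corollary~4.5]{osz-knot}, so $a$ is simple by Lemma~\ref{lem:closed}. Since $Y$ is irreducible \cite{gabai3}, so is $M$, and thus $M_c$ is taut.
\end{proof}

\section{The companion tori} \label{sec:tori}

For the rest of the paper $K$ is as in Theorem~\ref{thm:basket}, and we fix a knot $J$ together with an orientation-preserving identification of $S^3_0(J)$ with $Y=S^3_0(K)$. Then $\Delta_J=\Delta_K$, and $g(J)=g$ by \cite{gabai3}. This section is devoted to the following result.

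\begin{theorem} \label{thm:tori}
The dual knot $J^*\subset Y$ can be isotoped into $Q$.
\end{theorem}

We begin with two topological lemmas. The first is a special case of \cite[Theorem~1.1]{gabai-solid-tori}: the manifolds in question have $H_1\cong\Z$, and a $0$- or $1$-bridge braid of winding number one is the core.

\begin{lemma} \label{lem:solid-torus}
If a knot of winding number one in a solid torus is not isotopic to the core, then every nontrivial surgery on it is irreducible with incompressible boundary.
\end{lemma}

\begin{lemma} \label{lem:avoid}
Let $N$ be an irreducible sutured manifold, possibly closed. Let $E\subset\operatorname{int}(N)$ be the exterior of a hyperbolic knot, with meridian $\mu$ and with $\partial E$ incompressible in $N$. Suppose that $S$ is an incompressible decomposing surface with no component inside $E$, that $N\cut S$ is taut, and that $S\cdot\mu=0$. Then $E$ can be isotoped off $S$. The same holds for a disjoint union of such $E$.
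\end{lemma}

\begin{proof}
Minimize $|S\cap\partial E|$, so that the curves of intersection are essential, and suppose that it is nonzero. The surface $S\cap E$ is zero in $H_2(E,\partial E)$, so there is a locally constant function on $E\setminus S$ that increases by one across $S$. Let $U$ be a region where it is maximal. Then $\Phi=\partial U\cap S$ lies in $R_-(N\cut S)$. Replacing $\Phi$ with the annuli $\partial U\cap\partial E$ gives a homologous surface and changes the norm by $\chi(\Phi)$. By tautness, $\Phi$ consists of annuli. These are boundary-parallel in the hyperbolic manifold $E$, which contradicts minimality.
\end{proof}

Let $R\subset Y$ be a capped-off minimal genus Seifert surface for $J$, and define $M$, $a$, and $X_J$ as in Proposition~\ref{prop:simple}. The torus $\beta_j\times S^1$ meets $\ell_j$ once and misses the other $\ell_i$, so $\mu_j$ is nullhomologous in $Y$. By Lemma~\ref{lem:avoid} we may therefore assume that $R\subset Q$. In $\hS\times S^1$, the surface $R$ is nonseparating and misses every $\ell_j$, so it is homologous to $\pm\hS$. As it has genus $g$, it is a fiber. Thus $M$ is obtained from $R\times I$ by replacing each $N(\ell_j)$ with $E_j$. The $\ell_j$ are a basis of $H_1(R\times I)$, and it follows that the $\mu_j$ are a basis of $H_1(M)$.

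Now fix an index $i$, and write $\mu=\mu_i$ and $\lambda=\lambda_i$. We will find a copy of $E_i$ inside $X_J$. Suppose that $N\subset M$ is a balanced sutured manifold whose interior contains a submanifold $E$ that is isotopic in $M$ to $E_i$. Let $N^\lambda$ and $N^\mu$ be the results of replacing $E$ by a solid torus with meridian $\lambda$ or $\mu$, respectively. We will keep track of two conditions:
\begin{enumerate}[(a)]
\item $\SFH(N^\lambda)=0$;
\item no two elements of $\supp(N^\mu)$ differ by the core of the new solid torus.
\end{enumerate}
Both pass to the component of $N\cut S$ containing $E$, whenever $S$ is nice, disjoint from $E$, and $N\cut S$ is taut. This follows from (S2), since the other components have nonzero $\SFH$.

\begin{lemma} \label{lem:initial}
There is a nonseparating curve $c\subset R\setminus J^*$ such that $M_c$ satisfies (a) and (b).
\end{lemma}

\begin{proof}
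In $Y^\lambda$, a copy of $\hS$ next to $\ell_i$ compresses along $x_i$. So $[R]$ is represented there by a surface of genus $g-1$, and $\hfp(Y^\lambda|R)=0$ by the adjunction inequality. Lemma~\ref{lem:closed} now gives (a) for any $c$.

Isotope the torus $\beta_i\times S^1$, in the complement of the $\ell_j$ with $j\neq i$, so that it meets $R$ in essential curves. These are homologous to $\pm\beta_i$. Let $c$ be a parallel copy of one of them which misses the torus. The curves cut the torus into annuli, and any annulus with both ends on the same side of $R$ has intersection number zero with $\ell_i$. Hence one of the other annuli, say $A$, satisfies $A\cdot\ell_i\neq0$. This is a product annulus in $M_c^\mu$. By (S3) and (S2), every element of $\supp(M_c^\mu)$ is outer for $A$, and (b) follows.
\end{proof}

We say that a pair $(N,\ta)$ is \emph{admissible} if $N\subset M$ is a connected taut sutured manifold with $H_2(N)=0$, containing a copy $E$ of $E_i$ which satisfies (a) and (b), and $\ta$ is a simple tangle in $N$ whose exterior $X$ lies in $X_J$. By Lemmas~\ref{lem:inherit} and \ref{lem:avoid}, if $(N,\ta)$ is admissible and $S$ is a cutting surface with $S\cdot\mu=0$, then we can isotope $E$ off $S$, and the component of $N\cut S$ containing $E$ is again admissible.

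\begin{lemma} \label{lem:exists}
Admissible pairs exist.
\end{lemma}

\begin{proof}
The two maps $H_1(R_\pm;\Q)\to H_1(M;\Q)$ are given by a Seifert matrix $V$ of $J$ and its transpose. Their images together span $H_1(M;\Q)$, so they intersect in a subspace of dimension $2\rk V-2g$. The polynomial $\det(V-tV^T)$ has degree at most $\rk V$ and is divisible by $t^{2g-\rk V}$. Since $\Delta_J\neq1$, we conclude that $2\rk V-2g\geq2$.

This intersection is the image of the map $H_2(M,\partial M;\Q)\to H_1(M;\Q)$ sending $y$ to $y\cap R_-$. We can therefore choose an integral class $y$ with $y\cdot\mu=0$ and $y\cap R_-\neq0$ in $H_1(M;\Q)$. Proposition~\ref{prop:simple} and Lemma~\ref{lem:inherit} give a corresponding cutting surface $S$ for $(M_c,a)$. Any closed surface homologous to a nonzero multiple of $R$ must meet $S$, so $H_2(M\cut S)=0$. After isotoping $E_i$ off $S$, the component of $M_c\cut S$ containing it is admissible.
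\end{proof}

\begin{lemma} \label{lem:minimal}
There is an admissible pair $(N,\ta)$ such that $X$ is reduced and $\partial N$ is a torus.
\end{lemma}

\begin{proof}
Choose an admissible pair for which $\dim\SFH(N)$ is as small as possible, and let $\mathcal{A}$ be a family of product annuli in $X$ as in (S5). Any of these which compresses in $N$ bounds a cylinder $D^2\times I$. We replace the part of $\ta$ inside each outermost such cylinder by the core of the cylinder. This shrinks $X$, and the new tangle is simple by (S3) and Lemma~\ref{lem:inequality}. The annuli of $\mathcal{A}$ outside these cylinders are incompressible in $N$. Since $E$ is hyperbolic, we can isotope it off them. Cut along them and keep the component containing $E$. By (S3) the new pair is admissible and still minimal, and its exterior is a component of $X\cut\mathcal{A}$. So we may assume that $X$ is reduced.

Next, $X$ is horizontally prime. Indeed, a horizontal surface caps off to a cutting surface $S$ with $S\cdot\mu=0$; no closed components appear, since they would meet $\ta$ positively while $H_2(N)=0$. If the horizontal surface were not parallel to $R_\pm(X)$, then the side not containing $E$ would have $\dim\SFH\geq2$, contradicting minimality.

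The manifold $N$ is not a product because it contains an incompressible torus, so neither is $X$. By (S5) and simplicity, the differences of elements of $\supp(N)$ span $H_1(N;\Q)$. If $b_1(N)\geq2$, then there is a cutting surface $S$ with $[S]\neq0$ and $S\cdot\mu=0$. Some element of $\supp(N)$ is not outer for $S$, so $\dim\SFH(N\cut S)<\dim\SFH(N)$, again a contradiction. Hence $b_1(N)=1$. As $H_2(N)=0$, the boundary of $N$ is a torus.
\end{proof}

\begin{lemma} \label{lem:identify}
If $(N,\ta)$ is as in Lemma~\ref{lem:minimal}, then $N$ is a regular neighborhood of $E$, and it has exactly two sutures, both of slope $\lambda$.
\end{lemma}

\begin{proof}
After an isotopy of $M$ we may assume that $E=E_i$. The torus $\partial N$ is incompressible in $M$, because $N$ is neither a solid torus nor contained in a ball. So we can isotope it off the other $E_j$. None of them lies in $N$, since $b_1(N)=1$ and the $\mu_j$ are independent in $H_1(M)$. Thus $N^\mu$ is a submanifold of $R\times I$ which is bounded by a torus and contains $\ell_i$. Every torus in $R\times I$ is compressible and $\ell_i$ is primitive in homology, so $N^\mu$ is a solid torus in which $\ell_i$ has winding number one.

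If $\ell_i$ were not its core, then $N^\lambda$ would be taut by Lemma~\ref{lem:solid-torus}, contrary to (a). So $N$ is a regular neighborhood of $E$. Now $N^\lambda$ is a solid torus which is not taut, so the sutures have slope $\lambda$. They are then longitudes of the solid torus $N^\mu$, and by (b) and (S4) there are only two of them.
\end{proof}

\begin{lemma} \label{lem:empty}
If $(N,\ta)$ is as in Lemma~\ref{lem:minimal}, then $\ta$ is empty.
\end{lemma}

\begin{proof}
Call the sutures $s_1$ and $s_2$, and write $A_\pm$ for the annuli $R_\pm(N)$. Take a cutting surface representing a generator of $H_2(N,\partial N)$. This class has intersection number zero with every suture of $X$, and $R_\pm(X)$ are planar, so the boundary of the groomed surface lies in the sutures. Some component represents the generator, and it is a cutting surface by (S6). Being connected and incompressible, it is a fiber of $E$. The opposite generator gives another such fiber. We thus have cutting surfaces $F_1$ and $F_2$ which are oppositely oriented fibers, with $\partial F_k=s_k$.

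We have $[F_1]+[F_2]=[A_+]$ relative to the sutures, so each arc of $\ta$ meets $F_1\cup F_2$ exactly once. Suppose that $\ta$ contains an arc $a_0$. We may assume that it misses $F_1$. The manifold $N'=N\cut F_1$ is $F_1\times I$ with three parallel sutures, the middle one being $s_2$, and the two annuli between them are $A_+$ and $A_-$. It has $\dim\SFH(N')=2$ by (S3) and (S4). Lemma~\ref{lem:inherit} says that $X'=X\cut F_1^\circ$ also has $\dim\SFH(X')=2$.

Cut $X'$ into reduced pieces as in (S5). One piece $G$ has $\dim\SFH(G)=2$, and the others are products $P\times I$ with $\chi(P)<0$. The piece $G$ is horizontally prime because $2$ is prime. So $b_1(G)\leq1$ by (S5), and $\partial G$ is a torus.

Consider two of the sutures of $X'$, namely $s_2$ and the meridian of $a_0$. They cannot both be sutures of $G$, for then they would be parallel, whereas $s_2$ is essential in $N$ and the meridian is not. So one of them lies on a product piece $P\times I$. Both of these sutures are adjacent to $A_+$ on one side and to $A_-$ on the other. It follows that $P\times\partial I\subset A_+\cup A_-$, so $P\times I$ is a product region in $X$ itself. Its frontier consists of incompressible product annuli. Since $X$ is reduced, each of them cuts off a collar of a suture, and that collar does not contain $P\times I$ because $\chi(P)<0$. But then $X$ is a product, which is a contradiction.
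\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
Lemmas~\ref{lem:minimal}--\ref{lem:empty} provide, for each $i$, a submanifold $E_i'\subset X_J$ which is isotopic in $Y$ to $E_i$. The $E'_i$ are hyperbolic with incompressible boundary, so they are JSJ pieces of the exterior of $J$. They are distinct pieces because the $E_i$ are distinct JSJ pieces of $Y$, so we can take them to be disjoint. By the uniqueness of the JSJ decomposition of $Y$, their union is isotopic to $\bigcup E_i$.
\end{proof}

\begin{remark}
The hypotheses that $\Delta_K\neq1$ and that the $C_j$ are fibered were needed only in Lemmas~\ref{lem:exists} and \ref{lem:empty} respectively, apart from the fact that $g\geq2$. The tori are essential to the method, however, and we do not know whether every concordance class contains a hyperbolic knot characterized by its $0$-surgery.
\end{remark}

\section{Recovering the basket, part 1} \label{sec:part1}

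We may now assume that $J^*\subset Q$ and, by Lemma~\ref{lem:avoid}, that a minimal genus Seifert surface $\Sigma'$ for $J$ misses the $E_j$. Write $\hS'$ for the capped-off surface, and $v'$ for its point of intersection with $J^*$. As in Section~\ref{sec:tori}, the surface $\hS'$ is homologous to $\pm\hS$ in $\hS\times S^1$.

The $E_j$ are disjoint nontrivial knot exteriors in the 3-sphere containing $J$, and their meridians there are the $\mu_j$ \cite{gordon-luecke}. Their complement $U$ is therefore homeomorphic to the exterior of an $n$-component unlink \cite[Proposition~2.1]{budney}, in which each $\mu_j$ bounds a disk. We have
\[ U\setminus N(J)=Q\setminus N(J^*). \]
Our goal in this section is to show that this manifold has the same form as in \eqref{eq:model}.

Let $W$ be the result of cutting $U\setminus N(J)$ along $\Sigma'$. For $m\in\Z^n$, let $W(m)$, $U(m)$, and $Q(m)$ denote the fillings along the slopes $\mu_j+m_j\lambda_j$. These surgeries on the $\ell_j$ insert Dehn twists, so $Q(m)$ is a surface bundle over the circle, with $\hS'$ as a fiber. In particular $W(m)$ is the exterior of an arc in $\hS'\times I$, so it is a homology product.

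\begin{lemma} \label{lem:products}
The sutured manifold $W(m)$ is a product for every $m\in\Z^n$.
\end{lemma}

\begin{proof}
If every $m_j$ is $\pm1$, then $U(m)\cong S^3$. The image of $J$ is a knot whose $0$-surgery $Q(m)$ is fibered of genus $g$. By \cite{gabai3} this knot is fibered with fiber $\Sigma'$, so $W(m)$ is a product.

It now suffices to fix all but one coordinate $m_i$, and to show that if $m_i=\pm1$ both give products then so does every $m_i$. We use a theorem of Ni \cite[Theorem~1.1]{ni-product}: if a nontrivial surgery on a knot in $F\times I$ yields the product again, then either the knot has a one-crossing projection and the slope is integral, or the knot lies in a level surface and the slope is at distance one from the level framing $p$. Our two slopes $\mu_i\pm\lambda_i$ are at distance two, so the second case applies, and $p$ is either $\mu_i$ or $\lambda_i$. Filling along $p$ does not give a homology product, so $p=\lambda_i$. Every slope $\mu_i+m_i\lambda_i$ is at distance one from $p$, and hence yields a product.
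\end{proof}

Thus $W$ is the exterior of a link in $W(0)\cong\Sigma'\times I$, whose components form a basis of $H_1(\Sigma')$.

\begin{lemma} \label{lem:levels}
Let $F$ be a compact connected oriented surface with one boundary component. Let $L\subset F\times I$ be a framed link whose components are part of a basis of $H_1(F)$. Suppose that $(\frac1{m_1},\dots,\frac1{m_k})$-surgery on $L$ is a product for all $m\in\Z^k$. Then $L$ is isotopic to a union of simple closed curves in distinct levels, with the level framings.
\end{lemma}

\begin{proof}
It is enough to find an annulus in the exterior of $L$ from an essential curve on some $\partial N(L_i)$ to a curve $u\subset F\times\partial I$. Indeed, the first curve cannot be a meridian, as no sphere meets $L_i$ once. So $[u]$ is a nonzero multiple of $[L_i]$, and this multiple is $\pm1$ because $u$ is simple. We can then push $L_i$ across the annulus into a level near $F\times\partial I$, and apply induction to the other components. The framings must be the level framings, since otherwise some $\frac1m$-surgery on a single component would not be a homology product.

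Double the exterior of $L$ along $\Phi=F\times\partial I$. The result is an irreducible link exterior in $F\times S^1$, and doubling the given surgeries always yields $F\times S^1$. If all of the link's boundary tori lay on hyperbolic JSJ pieces, then for large $|m_j|$ the filled manifold would have a hyperbolic piece, by Thurston's Dehn surgery theorem. So, using the reflection if necessary, some $\partial N(L_i)$ lies on a Seifert fibered piece $Z$. We may assume that $\Phi\cap Z$ is essential in $Z$. It misses $\partial N(L_i)$, so it is vertical. If it is nonempty, then $Z$ contains a vertical annulus from $\partial N(L_i)$ to $\Phi$, as desired.

Otherwise $Z$ lies in the interior of $F\times I$. The boundary torus of $Z$ that separates it from $\partial(F\times I)$ is a JSJ torus, and it bounds a region $V\supset L_i$. This torus compresses in the handlebody $F\times I$, and $V$ does not lie in a ball. So $V$ is a solid torus, and $\partial V$ is incompressible outside $V$. By the homological hypothesis, $L_i$ has winding number one in $V$ and is the only component of $L$ there. Now $1$-surgery on $L_i$ alone gives a handlebody, in which $\partial V$ must compress. Lemma~\ref{lem:solid-torus} then says that $L_i$ is the core of $V$. This is impossible, because $\partial V$ is not parallel to $\partial N(L_i)$.
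\end{proof}

\begin{proposition} \label{prop:model}
There is an orientation-preserving homeomorphism $f:\hS\times S^1\to\hS'\times S^1$ with the following properties.
\begin{enumerate}[(1)]
\item It takes $J^*$ to $\{v'\}\times S^1$, and the meridian of $J$ to the $S^1$ factor.
\item It takes each $\ell_j$ to a curve $x_j'\times\{t'_j\}$ and $\lambda_j$ to the level framing, where $x_j'\subset\Sigma'$ is a simple closed curve and the $t_j'$ are distinct.
\end{enumerate}
Moreover, the $x'_j$ represent a free basis of $\pi_1(\Sigma')$, up to conjugating each of them.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:products} and \ref{lem:levels}, the knot $J$ is the binding of an open book $(\Sigma',h)$ on $U(0)$, and the $\ell_j$ lie on distinct pages with the page framings. Since $U$ is an unlink exterior, we have $U(0)\cong\#^n(S^1\times S^2)$, and the $\ell_j$ represent a free basis of its fundamental group up to conjugation.

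This group is the quotient of $\pi_1(\Sigma')$ by the relations $h_*(\gamma)=\gamma$. Both groups are free of rank $n$, so the quotient map is an isomorphism, and $h_*$ is the identity. Hence $h$ is isotopic to the identity rel boundary, and the exterior of $J$ in $U(0)$ is $\Sigma'\times S^1$. Performing $0$-surgery on $J$ gives the desired identification of $Q(0)=\hS\times S^1$ with $\hS'\times S^1$.
\end{proof}

\section{Recovering the basket, part 2} \label{sec:part2}

It remains to compare the curves $x_j'$ and heights $t_j'$ with the $x_j$ and $t_j$. We start with the closed surfaces. Since $g\geq2$, the $S^1$ factor generates the center of $\pi_1(\hS\times S^1)$, and we orient $J$ so that $f$ preserves its direction. The subgroup $\pi_1(\hS)$ is the kernel of the unique surjection to $\Z$, up to sign, that kills every $\ell_j$. So $f$ is homotopic to $\bar f\times\mathrm{id}$ for some orientation-preserving homeomorphism $\bar f:\hS\to\hS'$. The oriented curves $\bar f(x_j)$ and $x'_j$ are isotopic in $\hS'$, and in particular $x_i'\cdot x_j'=x_i\cdot x_j$. We must upgrade this to a statement about the punctured surfaces.

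\begin{lemma} \label{lem:dual-curves}
For each $k$ there is a simple closed curve $c_k\subset\Sigma'$ whose geometric intersection number with $x'_j$ is $\delta_{jk}$.
\end{lemma}

\begin{proof}
The torus $\beta_k\times S^1$ meets $Q$ in a punctured torus with boundary $\mu_k$. Its intersection number with $J^*$ is zero, because $J^*$ is homotopic to the $S^1$ factor. By tubing along $J^*$ we get a class in the second relative homology of $Q\setminus N(J^*)$. Let $S$ be a norm-minimizing representative of this class with $\partial S=\mu_k$. The component of $S$ with boundary is not a disk, since no sphere in $\hS\times S^1$ meets $\ell_k$ once.

By \cite[Corollary~2.4]{gabai2}, the surface $S$ remains norm-minimizing in all but at most one Dehn filling of $\partial N(J^*)$. The exception is $U$, where its class is represented by a disk. So $S$ is norm-minimizing in $Q$, and its component with boundary is a punctured torus. This caps off to a torus in $\Sigma'\times S^1$ that meets $f(\ell_k)$ once and misses the other $f(\ell_j)$. The torus is nonseparating, hence incompressible, and so it is isotopic to $c_k\times S^1$ for some curve $c_k$. Projecting to $\Sigma'$ shows that $c_k$ has the required intersection numbers.
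\end{proof}

\begin{lemma} \label{lem:polygon}
The surface $\hS'$ is obtained by pairing the sides of a $2n$-gon $P$, with all corners identified to one point $v_0$, in such a way that each $x'_j$ is an arc in $P$ joining the $j$th pair of sides and $v'$ lies in the interior of $P$.
\end{lemma}

\begin{proof}
Put the $x_j'$ and $c_k$ in general and minimal position in $\Sigma'$. Let $\Omega_k$ be the component of $\Sigma'\setminus\bigcup x'_j$ that contains the arc $c_k\setminus x'_k$. If $c_k\cdot c_l\neq0$, then $\Omega_k=\Omega_l$. Up to signs, the matrix $(c_k\cdot c_l)$ is the inverse of $(x_k\cdot x_l)$. No reordering makes the latter block diagonal, since the basket is connected, so the same is true of the former. Hence the $\Omega_k$ are all the same region $\Omega$.

Choose $v_0\in\Omega$, and join it by disjoint arcs in $\Omega$ to both sides of each point $c_k\cap x'_k$. This produces a bouquet of loops $\beta'_1,\dots,\beta'_n$ with $|\beta'_k\cap x'_j|=\delta_{jk}$. They are independent in $H_1(\hS')$ and there are $2g$ of them, so their complement is a disk.
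\end{proof}

\begin{lemma} \label{lem:corner}
There is a corner of $P$ which is not separated from $v'$ by any single arc $x_j'$. Consequently, after isotoping each $x'_j$ in $\Sigma'$, the tuple $(\hS',v',x'_1,\dots,x'_n)$ is a polygon model.
\end{lemma}

\begin{proof}
Given such a corner, slide $v'$ to it along a path in $P$. For each $j$ the path is homotopic in $P$ to one missing $x_j'$, so the slide takes $x'_j$ to a curve isotopic in $\hS'\setminus\{v_0\}$ to the straight chord. Thus the second claim follows from the first.

Let $I_j$ be the interval of corners that $x'_j$ separates from $v'$. Radial projection from $v'$ retracts $\Sigma'$ onto the bouquet, so $\pi_1(\Sigma')$ is free on the $\beta'_j$. The curve $x'_j$ is represented by the cyclic word $w_j$ read along the sides with both endpoints in $I_j$. In particular $|I_j|\geq2$.

The $2n$ ends of the loops $\beta'_j$ at $v_0$ are the vertices of a cycle $\Lambda$, whose edges are the corners of $P$. The Whitehead graph $\Gamma$ of the words $w_j$ has the same vertices, and one edge for each pair of cyclically consecutive letters. The word $w_j$ contributes the edges of $\Lambda$ at the interior corners of $I_j$. The two extreme corners of $I_j$ are the two edges of $\Lambda$ at one end $h_j$ of $\beta'_j$, and passing from the last letter of $w_j$ to the first contributes an edge joining the two neighbors of $h_j$. We say that $h_j$ is \emph{skipped}. Thus the $w_j$ are cyclically reduced, and exactly $n$ vertices are skipped.

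By Proposition~\ref{prop:model} the $w_j$ are conjugate to the elements of a basis. Whitehead's lemma \cite{whitehead,stallings} then says that $\Gamma$ is disconnected or has a cut vertex. We suppose that every corner lies in some $I_j$, and we will contradict this.

Let $q$ be an edge of $\Lambda$ that is missing from $\Gamma$. Then $q$ is an extreme corner of every $I_j$ that contains it, and there are at most two such $j$. If there were only one, then the neighboring corner on the other side of $x'_j$ would lie in none of the intervals. So there are two, and both endpoints of $q$ are skipped.

Now delete any vertex, so that $\Lambda$ becomes a path $p_1,\dots,p_{2n-1}$. Let $p_r,\dots,p_s$ be a maximal subpath whose edges are all missing from $\Gamma$, with $r<s$. Its vertices are all skipped, so it is not the whole path, and by symmetry we may assume that $r>1$. Then $\Gamma$ contains the edge $p_{r-1}p_r$ and the edges $p_{k-1}p_{k+1}$ for $r\leq k<s$, and these connect $p_r,\dots,p_s$ to each other. Hence $\Gamma$ minus any vertex is connected, which is the desired contradiction.
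\end{proof}

We now have two polygon models with the same crossing graph. From here on, $\beta'_j$ denotes the $j$th side of the new model, a loop based at $v'$.

\begin{lemma} \label{lem:match}
We can isotope $\bar f$ so that $\bar f(v)=v'$ and each $\bar f(x_j)$ is isotopic to $x_j'$ in $\hS'\setminus\{v'\}$.
\end{lemma}

\begin{proof}
Choose $k$ so that the crossing graph remains connected when the vertex $k$ is deleted. The union of the chords $x_j$ with $j\neq k$ is then connected, so its complement in $\hS$ consists of disks and one annulus with core $\beta_k$. Thus $\beta_k$ is the only essential curve, up to isotopy, with geometric intersection number zero with all of these $x_j$. The same holds for $\beta_k'$, so $\bar f(\beta_k)$ is isotopic to $\beta'_k$.

The curves in each of the pairs $(\beta_k,x_k)$ and $(\beta'_k,x'_k)$ meet once, so we can isotope $\bar f$ to take the first pair to the second. Sliding along the arc $\beta'_k\setminus x'_k$, we can also arrange that $\bar f(v)=v'$. For $j\neq k$, the curves $\bar f(x_j)$ and $x'_j$ miss $\beta'_k$. They are not isotopic to $\beta'_k$, because $x_j$ crosses some $x_l$ with $l\neq k$. Since they are isotopic in $\hS'$, they are isotopic in $\hS'\setminus\beta'_k$, which does not contain $v'$.
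\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basket}]
The genus was computed in Lemma~\ref{lem:genus}. By Lemma~\ref{lem:match} we may identify $\Sigma$ with $\Sigma'$ so that $x_j=x'_j$ as oriented curves. It remains to compare the heights.

Lift $f$ to the infinite cyclic covers $\hS\times\R\to\hS'\times\R$, and lift the heights to $\R$ so that $x_j\times\{t_j+m\}$ is sent to $x'_j\times\{t'_j+m\}$ for all $m\in\Z$. Suppose that $x_i\cdot x_j\neq0$. Then $x_i\times\{t\}$ is homologous in the complement of $x_j\times\{u\}$ to a cycle near the lower end if and only if $t<u$. The lift of $f$ preserves this condition, so
\[ t_i+m<t_j\quad\Longleftrightarrow\quad t'_i+m<t'_j\qquad\text{for all }m\in\Z. \]
Therefore, along the straight line from $(t_j)$ to $(t_j')$ in $\R^n$, two curves which cross are never at the same height modulo $\Z$. Curves which do not cross are disjoint. This line thus defines an isotopy in $\Sigma\times S^1$ between the oriented framed links $\bigcup x_j\times\{t_j\}$ and $\bigcup x_j\times\{t'_j\}$.

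We now glue the $E_j$ back in. By \eqref{eq:model} and Proposition~\ref{prop:model}, we obtain an orientation-preserving homeomorphism from the exterior of $K$ to the exterior of $J$. It preserves meridians, since both are the $S^1$ factor, and so $J=K$.
\end{proof}

\begin{thebibliography}{FHK08}

\bibitem[Bra80]{brakes}
W.~R. Brakes.
\newblock Manifolds with multiple knot-surgery descriptions.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 87(3):443--448, 1980.

\bibitem[BS21]{bs-equivalence}
J.~A. Baldwin and S.~Sivek.
\newblock On the equivalence of contact invariants in sutured {F}loer homology theories.
\newblock {\em Geom. Topol.}, 25(3):1087--1164, 2021.

\bibitem[BS22a]{bs-52}
J.~A. Baldwin and S.~Sivek.
\newblock Characterizing slopes for $5_2$.
\newblock arXiv:2209.09805, 2022.

\bibitem[BS22b]{bs-zero}
J.~A. Baldwin and S.~Sivek.
\newblock Zero-surgery characterizes infinitely many knots.
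\newblock arXiv:2211.04280, 2022.

\bibitem[Bud06]{budney}
R.~Budney.
\newblock {JSJ}-decompositions of knot and link complements in $S^3$.
\newblock {\em Enseign. Math. (2)}, 52:319--359, 2006.

\bibitem[FHK08]{fhk}
R.~Furihata, M.~Hirasawa, and T.~Kobayashi.
\newblock Seifert surfaces in open books, and a new coding algorithm for links.
\newblock {\em Bull. Lond. Math. Soc.}, 40(3):405--414, 2008.

\bibitem[Gab83]{gabai1}
D.~Gabai.
\newblock Foliations and the topology of $3$-manifolds.
\newblock {\em J. Differential Geom.}, 18(3):445--503, 1983.

\bibitem[Gab87a]{gabai2}
D.~Gabai.
\newblock Foliations and the topology of $3$-manifolds. {II}.
\newblock {\em J. Differential Geom.}, 26(3):461--478, 1987.

\bibitem[Gab87b]{gabai3}
D.~Gabai.
\newblock Foliations and the topology of $3$-manifolds. {III}.
\newblock {\em J. Differential Geom.}, 26(3):479--536, 1987.

\bibitem[Gab87c]{gabai-band}
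D.~Gabai.
\newblock Genus is superadditive under band connected sum.
\newblock {\em Topology}, 26(2):209--210, 1987.

\bibitem[Gab89]{gabai-solid-tori}
D.~Gabai.
\newblock Surgery on knots in solid tori.
\newblock {\em Topology}, 28(1):1--6, 1989.

\bibitem[GL89]{gordon-luecke}
C.~McA. Gordon and J.~Luecke.
\newblock Knots are determined by their complements.
\newblock {\em J. Amer. Math. Soc.}, 2(2):371--415, 1989.

\bibitem[Juh06]{juhasz-sutured}
A.~Juh\'asz.
\newblock Holomorphic discs and sutured manifolds.
\newblock {\em Algebr. Geom. Topol.}, 6:1429--1457, 2006.

\bibitem[Juh08]{juhasz-decomp}
A.~Juh\'asz.
\newblock Floer homology and surface decompositions.
\newblock {\em Geom. Topol.}, 12(1):299--350, 2008.

\bibitem[Juh10]{juhasz-polytope}
A.~Juh\'asz.
\newblock The sutured {F}loer homology polytope.
\newblock {\em Geom. Topol.}, 14(3):1303--1354, 2010.

\bibitem[KLT20]{klt}
\c{C}.~Kutluhan, Y.-J. Lee, and C.~H. Taubes.
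\newblock $\mathrm{HF}=\mathrm{HM}$, {I}: {H}eegaard {F}loer homology and {S}eiberg--{W}itten {F}loer homology.
\newblock {\em Geom. Topol.}, 24(6):2829--2854, 2020.

\bibitem[KM10]{km-excision}
P.~B. Kronheimer and T.~S. Mrowka.
\newblock Knots, sutures, and excision.
\newblock {\em J. Differential Geom.}, 84(2):301--364, 2010.

\bibitem[Lek13]{lekili}
Y.~Lekili.
\newblock Heegaard {F}loer homology of broken fibrations over the circle.
\newblock {\em Adv. Math.}, 244:268--302, 2013.

\bibitem[LY22a]{li-ye-guts}
Z.~Li and F.~Ye.
\newblock The guts of nearly fibered knots.
\newblock arXiv:2208.05382, 2022.

\bibitem[LY22b]{li-ye-heegaard}
Z.~Li and F.~Ye.
\newblock Instanton {F}loer homology, sutures, and {H}eegaard diagrams.
\newblock {\em J. Topol.}, 15(1):39--107, 2022.

\bibitem[MP21]{manolescu-piccirillo}
C.~Manolescu and L.~Piccirillo.
\newblock From zero surgeries to candidates for exotic definite four-manifolds.
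\newblock arXiv:2102.04391, 2021.

\bibitem[MS26]{merz-santoro}
A.~Merz and D.~Santoro.
\newblock Zero-surgery characterises {W}hitehead doubles.
\newblock arXiv:2610.10338, 2026.

\bibitem[Ni11]{ni-product}
Y.~Ni.
\newblock Dehn surgeries on knots in product manifolds.
\newblock {\em J. Topol.}, 4(4):799--816, 2011.

\bibitem[OS04]{osz-knot}
P.~Ozsv\'ath and Z.~Szab\'o.
\newblock Holomorphic disks and knot invariants.
\newblock {\em Adv. Math.}, 186(1):58--116, 2004.

\bibitem[Oso06]{osoinach}
J.~K. Osoinach, Jr.
\newblock Manifolds obtained by surgery on an infinite number of knots in $S^3$.
\newblock {\em Topology}, 45(4):725--733, 2006.

\bibitem[Pic20]{piccirillo}
L.~Piccirillo.
\newblock The {C}onway knot is not slice.
\newblock {\em Ann. of Math. (2)}, 191(2):581--591, 2020.

\bibitem[Sta99]{stallings}
J.~R. Stallings.
\newblock Whitehead graphs on handlebodies.
\newblock In {\em Geometric group theory down under (Canberra, 1996)}, pages 317--330. de Gruyter, Berlin, 1999.

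\bibitem[Whi36]{whitehead}
J.~H.~C. Whitehead.
\newblock On certain sets of elements in a free group.
\newblock {\em Proc. London Math. Soc. (2)}, 41:48--56, 1936.

\bibitem[Yas15]{yasui}
K.~Yasui.
\newblock Corks, exotic 4-manifolds and knot concordance.
\newblock arXiv:1505.02551, 2015.

\end{thebibliography}

\end{document}
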